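\documentclass{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\R{{\mathbb R}}\def\F{{\mathbb F}}
\def\A{{\mathbb A}}\def\P{{\mathbb P}}
\def\Sel{{\rm Sel}}\def\den{{\rm den}}\def\Res{{\rm Res}}\def\Vol{{\rm Vol}}\def\diag{{\rm diag}}
\def\cF{{\mathcal F}}\def\cP{{\mathcal P}}\def\cL{{\mathcal L}}\def\cK{{\mathcal K}}
\def\cG{{\mathcal G}}\def\cO{{\mathcal O}}\def\cM{{\mathcal M}}\def\z{{\mathbf z}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}{\noindent{\bf Proof:}}{$\Box$\vspace{2ex}}

\begin{document}
\title{Average size of the $2$-Selmer group of Jacobians of hyperelliptic curves with no marked point}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
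Shankar and Wang showed that the Jacobians of hyperelliptic curves over $\Q$ with a marked rational non-Weierstrass point have $2$-Selmer groups of average size at most $6$. In this paper, we remove the marked point and determine the average exactly. When all hyperelliptic curves $z^2=f(x,y)$ of genus $g\ge2$ are ordered by height, the average is $6$ if $g$ is even, as predicted by Poonen and Rains. If $g$ is odd it is $3+3\rho_g$, where $\rho_g$ is the density of curves having a divisor class of degree one everywhere locally. The average Mordell--Weil rank is therefore at most $5/2$ in every genus. We prove a uniform statement that also covers the family of Shankar and Wang, with equality.
\end{abstract}
\tableofcontents

\section{Introduction}

In \cite{SW,SW2}, Arul Shankar and Xiaoheng Wang carried the method of Bhargava and Gross \cite{BG} over to hyperelliptic curves of genus $g\ge2$ with a marked rational non-Weierstrass point. Put $n=2g+2$. These curves have minimal integral equations
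\begin{equation}\label{monic}
z^2=x^n+c_2x^{n-2}+\cdots+c_n,
\end{equation}
and are ordered by $\max|c_i|^{1/i}$. The published result is:

\begin{theorem}[\cite{SW2}]\label{old}
The $2$-Selmer groups of the Jacobians of the curves \eqref{monic} have average size at most $6$.
\end{theorem}

The preprint \cite{SW} asserts equality. The lower bound needs a uniformity estimate, which Bhargava, Shankar and Wang record as open in their extension of Theorem \ref{old} to global fields \cite{BSW3}.

Here we treat all hyperelliptic curves of genus $g\geq 2$, that is, all curves
$$C_f:\ z^2=f(x,y)=f_0x^n+f_1x^{n-1}y+\cdots+f_ny^n$$
with $f_i\in\Z$ and discriminant $\Delta(f)\ne0$. We order the equations by the height $\max|f_i|$. Write $J_f$ for the Jacobian and $J_f^1$ for the variety of divisor classes of degree one. Call a place $v$ \emph{obstructed} for $f$ if $J_f^1(\Q_v)=\emptyset$, and let $\rho_g$ be the density of curves with no obstructed place. We have $\rho_g=1$ for even $g$, and $0<\rho_g<1$ for odd $g$. Our main result is the following.

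\begin{theorem}\label{main}
Fix $g\ge2$ and order all hyperelliptic curves of genus $g$ over $\Q$ by height. The average size of $\Sel_2(J_f)$ is $6$ if $g$ is even, and $3+3\rho_g$ if $g$ is odd. In the latter case, the average is $6$ over the curves with no obstructed place and $3$ over the others.
\end{theorem}

Every integer $r\ge0$ satisfies $r\le 2^r/2$ and $r\le1+2^r/4$. This gives:

\begin{corollary}
The average $2$-Selmer rank and the average Mordell--Weil rank of the Jacobians of all hyperelliptic curves of genus $g$ have limit superior at most $3/2+\rho_g\le5/2$.
\end{corollary}

In fact, we prove one statement that contains both families. For real $A,Y\ge1$ put
$$d=n(n+1)/2,\qquad X=AY,\qquad N=A^{n+1}Y^d.$$
Let $\cF(A,Y)$ be the set of integral forms with $f_0\Delta(f)\ne0$ and $|f_i|\le AY^i$. Let $f^{(\infty)}$ be the real form with coefficients $f_i/(AY^i)$, and put $f^{(p)}=f$ for primes $p$. An \emph{acceptable weight} is a product $\phi(f)=\prod_v\phi_v(f^{(v)})$ of functions with values in $[0,1]$, where $\phi_\infty$ is continuous with compact support, each $\phi_p$ is locally constant on $\Z_p^{n+1}\setminus\{\Delta=0\}$, and for all large $p$ we have $\phi_p(f)=1$ whenever $p^2\nmid\Delta(f)$. Put $\kappa(f)=6$ if $f$ has no obstructed place, and $\kappa(f)=3$ otherwise.

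\begin{theorem}\label{uniform}
For every acceptable weight $\phi$,
$$\sum_{f_0\Delta(f)\ne0}\phi(f)\bigl(\#\Sel_2(J_f)-\kappa(f)\bigr)=o(N)\qquad\text{as }AY\to\infty.$$
\end{theorem}

The case $Y=1$ gives Theorem \ref{main}, and the case $A=1$ gives equality in Theorem \ref{old}.

For even $g$, Theorem \ref{main} proves the first moment of the distribution conjectured by Poonen and Rains \cite[Conjecture 1.8]{PR}. We prove nothing about higher moments. The closest earlier work is that of Bhargava, Shankar and Swaminathan \cite{BSS}. They prove the upper bound $6$ for locally soluble curves of genus one, and announce the same upper bound for locally soluble curves of every genus; we have not seen a proof of the announced result. Theorem \ref{main} gives equality and assumes no local solubility. Two ideas used below come from \cite{BSS} and \cite{Sw}: passing to the monic quadratic twist, where Selmer elements become symmetric matrices that essentially have rank one modulo $f_0$, and counting such matrices by Poisson summation.

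In Section 2, we represent Selmer elements by pairs $(f_0,B)$, where $B$ is a rational symmetric matrix whose minors have denominators dividing $f_0$, up to a power of $2$. Obstructed places force us to use quaternionic forms of the orthogonal group as well as the split form. In Section 3, we regard these pairs as integral points on the cone over the Lagrangian Grassmannian.

In Section 4, we count orbits. Choosing a suitable chart on the Grassmannian gives a cusp estimate that is uniform in $A$ and $Y$ and holds for every inner form. We then prove the uniformity estimate. As in \cite{B}, we trade orbits whose discriminant is divisible by $p^2$ for orbits that satisfy a condition of codimension two modulo $p$. We produce the latter by Poitou--Tate duality, changing one local condition as in \cite{KMR}. In Section 5, duality is used once more, to show that our upper bounds for the quaternionic forms are attained.

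Throughout, $m=g+1$ and $p_0$ is a large constant depending on $g$. The letter $\delta$ denotes a positive constant that may change from line to line. Implied constants never depend on $A$ or $Y$, and $o(\cdot)$ refers to $X\to\infty$.

\section{Orbit parameterization}

Let $k$ be a field of characteristic zero. Let $Q$ be the $n\times n$ matrix with ones on the antidiagonal and zeros elsewhere, and let $V$ be the space of symmetric $n\times n$ matrices. The group $G={\rm PSO}(Q)$ acts on $V$ by $\gamma\cdot B=\gamma B\gamma^t$. A \emph{pair} is an element $(a,B)$ of $k^\times\times V(k)$. It has a self-adjoint operator $T=Q^{-1}B$ and an \emph{invariant} $f(x)=a\det(x-T)$. We identify a binary form with the polynomial $f(x,1)$.

\subsection{Rational orbits and inner forms}

Fix a separable $f$ of degree $n$ with leading coefficient $a$. Put $J=J_f$ and $L=k[x]/f=k[\beta]$, and for $\alpha\in L$ put
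$$\langle\lambda,\mu\rangle_\alpha={\rm Tr}_{L/k}\bigl(a\alpha\lambda\mu/f'(\beta)\bigr).$$
The form $\langle\,,\rangle_1$ has the maximal isotropic subspace $P_0={\rm Span}\{1,\ldots,\beta^g\}$. Identify $(L,\langle\,,\rangle_1)$ with $(k^n,Q)$ so that $P_0$ lies in a fixed ruling $\mathcal R$. Multiplication by $\beta$ then gives a base pair with invariant $f$. Since $J[2]$ is unchanged by quadratic twists, we may apply \cite[\S2]{SW} to $f/a$. We use the following facts; see \cite{BGW} for twisting and \cite[\S\S9--10]{PS} for the Weil pairing.

\begin{enumerate}
\item[(O1)] The pairs with invariant $f$ form one geometric orbit, with stabilizer $(\Res_{L/k}\mu_2)_{N=1}/\mu_2\simeq J[2]$. For $c\in H^1(k,G)$, let $(G_c,V_c)$ be the twist of $(G,V)$. The $G_c(k)$-orbits of pairs in $k^\times\times V_c(k)$ with invariant $f$ correspond to the classes $\xi\in H^1(k,J[2])$ that map to $c$. We call $\xi$ \emph{split} if $c$ is trivial.
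\item[(O2)] Let $W\in H^1(k,J[2])$ be the image of $-1$ under the connecting map of
$1\to J[2]\to\Res_{L/k}\mu_2/\mu_2\to\mu_2\to1$.
Conjugation by a reflection induces $\xi\mapsto\xi+W$. The Weil pairing is induced by the standard pairing on $\Res_{L/k}\mu_2$, and $\xi$ lifts to $H^1(k,(\Res_{L/k}\mu_2)_{N=1})$ if and only if $\xi\cup W=0$. Such a class comes from an $\alpha\in L^\times$ of square norm, whose image in $L^\times/L^{\times2}k^\times$ determines $\{\xi,\xi+W\}$. It is split if and only if $\langle\,,\rangle_\alpha$ is, and is then represented by multiplication by $\beta$.
\item[(O3)] The classes $0$ and $W$ are split, and are called \emph{distinguished}. A pair is distinguished if there is a rational $g$-plane $\Pi$ such that $\Pi+T\Pi$ is an isotropic $m$-plane.
\end{enumerate}
A pair is \emph{irreducible} if its invariant is separable and its class is not distinguished.

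We also need two global facts. First, there are local invariants $t:H^1(\Q_v,G)\to\pi_1(G)$, bijective for finite $v$, and $H^1(\Q,G)$ is identified with the set of tuples $(c_v)$, almost all trivial, for which
\begin{equation}\label{recip}
\textstyle\sum_vt(c_v)=0
\end{equation}
(\cite[\S\S1--2]{K1}, \cite[Theorem 6.22]{PlR}). So a global class that is split away from one prime is split. For odd $g$ we have $t=(t_+,t_-)\in(\Z/2)^2$, the Brauer classes of the two components of the Clifford algebra. A reflection interchanges them. Their sum is the class of the underlying central simple algebra \cite[(9.14)]{KMRT}, so $t_+(\xi)+t_-(\xi)=\xi\cup W$.

Second, suppose that a Selmer group $\cG\subset H^1(\Q,J[2])$ is defined by local subgroups that contain self-annihilating subgroups with indices $i_v$. Let $\cG^*$ be defined by their annihilators. The Greenberg--Wiles formula \cite[(8.7.9)]{NSW} gives
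\begin{equation}\label{GW}
\#\cG=\#\cG^*\textstyle\prod_vi_v.
\end{equation}

\subsection{Soluble orbits}

Let $k=\Q_v$, and let $K_v\subset H^1(k,J[2])$ be the image of $J(k)/2J(k)$. It is its own annihilator, and $\#K_v/\#J[2](k)=|2|_v^{-g}$. Put
$$K_v^-=\{\xi\in K_v:\xi\cup W=0\},\qquad K_v^+=K_v+\langle W\rangle,\qquad K_v^\circ=K_v^-+\langle W\rangle.$$
The image of $W$ in $H^1(k,J)$ is the class of $J^1$, and a point of $J(k)$ is represented by a line bundle over $k$ exactly when its class lies in $K_v^-$ (\cite{L}, \cite[\S\S9--10]{PS}). So all four groups agree if $v$ is unobstructed. If $v$ is obstructed, both inclusions $K_v^-\subset K_v\subset K_v^+$ have index two. In either case $K_v^+$ and $K_v^-$ are each other's annihilators, and $K_v^\circ$ is its own annihilator.

A curve over $\Q_v$ always has a rational divisor class of degree $g-1$ (\cite{L}, \cite{GH}). Ours also have one of degree $2$. Hence no place is obstructed when $g$ is even.

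\begin{proposition}\label{inv}
Every class in $K_v^\circ$ is split. If $v$ is obstructed, then with a labelling of $t_\pm$ independent of $v$, the invariant $t$ takes the values
$$(0,0),\quad(0,0),\quad(0,1),\quad(1,0)$$
on the four cosets $K_v^-$, $W+K_v^-$, $K_v\setminus K_v^-$, $W+(K_v\setminus K_v^-)$, respectively.
\end{proposition}
\begin{proof}
Let $F$ be the variety of $g$-planes in $L$ that are isotropic for both $\langle\,,\rangle_1$ and $\langle\,,\rangle_\beta$. Each $\Pi\in F$ lies in a unique member $P(\Pi)$ of $\mathcal R$, and the second form cuts $P(\Pi)$ in two hyperplanes $\Pi$ and $\tau\Pi$. By \cite[\S2.2]{Wa} (see also \cite[\S3]{SW}), $F$ is a torsor for the Jacobian $J'$ of $z^2=f/a$, we have $\tau(\Pi+j)=\tau\Pi-j$ for $j\in J'$, and translation by $J'[2]$ is the action of the stabilizer.

The plane $\Pi_0={\rm Span}\{1,\ldots,\beta^{g-1}\}$ is fixed by $\tau$, because $\langle\,,\rangle_\beta$ has rank one on $P_0$. Thus $j\mapsto P(\Pi_0+j)$ is invariant under $-1$. Since $J$ is a quadratic twist of $J'$, we obtain a $J[2]$-equivariant morphism $J\to\mathcal R$ over $k$.

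If $\xi\in K_v$, the twist of $J$ by $\xi$ has a rational point, and hence so does the twist of $\mathcal R$. If moreover $\xi$ comes from $\alpha$, this says that $\langle\,,\rangle_\alpha$ is split. That proves the first assertion. For odd $g$, the twist of $\mathcal R$ embeds in the twisted projective space of one half-spin representation. The corresponding invariant, which we call $t_+$, therefore vanishes on $K_v$. Then $t_-(\xi)=\xi\cup W$ on $K_v$, and adding $W$ interchanges $t_+$ and $t_-$.
\end{proof}

The pairs $(f,\xi)$ over $\Q_v$ form a finite covering space of $\{f_0\Delta\ne0\}$. The image of $\xi$ in $H^1(\Q_v,G)$ is locally constant on it. So is membership in each of the above cosets, since solubility is locally constant in a smooth proper family.

\subsection{Integral orbits}

A pair $(a,B)$ over $\Q_p$ is \emph{integral} if $a$ times every minor of $B$, including the empty minor $1$, lies in $\Z_p$. This condition is preserved by $G(\Z_p)$ and by translating $B$ by $V(\Z_p)$. It implies that $f\in\Z_p[x]$, and translation by $p^jV(\Z_p)$ does not change $f$ modulo $p^j$.

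The next result is a variant of \cite[Theorem 1.4]{BSS}. Its proof uses the correspondence between modules on a double cover and binary quadratic forms (compare \cite{Wo}).

\begin{proposition}\label{integral}
If $f\in\Z_p[x]$, every class in $K_p^\circ$ is represented by a $B$ such that $(4^na,B)$ is integral.
\end{proposition}
\begin{proof}
There is an integral reflection, so it is enough to represent one of $\xi$ and $\xi+W$, where $\xi\in K_p^-$. The class $\xi$ comes from a rational divisor $\sum n_iP_i$ of degree zero, which we may take to avoid infinity and the Weierstrass points. Its element $\alpha$ is $\prod(x(P_i)-\beta)^{n_i}$ by \cite{PS}.

Let $\pi:C_f\to\P^1$ be the double cover and let $\mathcal N=\cO(\sum n_iP_i-\pi^*\infty)$. Extend $\mathcal N$ to a coherent sheaf on the model $z^2=f$ over $\Z_p$, push it forward, and take the double dual. This gives a vector bundle $E$ of rank two on the regular surface $\P^1_{\Z_p}$, with $\det E\simeq\cO(-m-2)$. It has a map $z:E\to E(m)$ of trace zero and determinant $-f$. Hence $\varphi(e,e')=e\wedge ze'$ is a symmetric form with values in $\cO(-2)\simeq\omega$, and $\det\varphi$ is a unit times $f$. Define $\cM$ by
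$$0\to E\xrightarrow{\ \varphi\ }E^\vee\otimes\omega\to\cM\to0.$$
For $u\in H^0(\cM)$, choose lifts $u_0$ and $u_\infty$ over the two standard affine lines, and put
$$\langle u,u'\rangle=\sum_{f(\theta)=0}\Res_\theta\,(u_0\varphi^{-1}u'_0).$$
The resolution is self-dual, so Grothendieck--Serre duality identifies $R\Gamma(\cM)$ with its $\Z_p$-dual. Up to sign, it induces this pairing on $H^0$. Therefore $H^0(\cM)\to{\rm Hom}(H^0(\cM),\Z_p)$ is onto, and $\Lambda=H^0(\cM)/\text{torsion}$ is a self-dual lattice.

Let $e$ be the rational section $1$ of $\mathcal N$. On the generic fibre, $e$ and $ze$ form a basis of $E$ near the roots of $f$, and in this basis $\varphi=\varphi(e,e)\diag(1,-f)$. Here $\varphi(e,e)$ is the norm of $e$, a constant times $\prod(x-x(P_i))^{n_i}dx$. So $\Lambda\otimes\Q_p$, with multiplication by $x$, is isomorphic to $L$ with a scalar multiple of $\langle\,,\rangle_\alpha$. It is split by Proposition \ref{inv}.

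The difference $u_0\varphi^{-1}u_0'-u_\infty\varphi^{-1}u_\infty'$ lies in $\Z_p[x^{\pm1}]dx$. By the residue theorem,
$$\langle u,xu'\rangle\equiv\pm u_\infty(\infty)\,\varphi(\infty)^{-1}\,u'_\infty(\infty)\pmod{\Z_p}.$$
Thus the matrix $B$ of $\langle u,xu'\rangle$ in a basis of $\Lambda$ is an integral matrix plus $\pm\Gamma^t\varphi(\infty)^{-1}\Gamma$, with $\Gamma$ integral of size $2\times n$. All minors of $\varphi(\infty)^{-1}$ lie in $a^{-1}\Z_p$, and hence so do those of $B$.

For odd $p$, the lattice $\Lambda$ is isometric to the standard one. For $p=2$, replace it by a maximal even lattice containing $2\Lambda$. This is isometric to the standard lattice and lies in $\frac12\Lambda$, so the denominators of the minors grow by at most $4^n$.
\end{proof}

The split group $G$ has class number one. A split global class with prescribed integral representatives at the primes therefore has a global integral representative that is $G(\Z_p)$-equivalent to each of them.

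If $p>p_0$ and the binary form $f\bmod p$ has a simple root over $\overline\F_p$, then $C_f(\Q_p)\ne\emptyset$ by the Weil bound and Hensel's lemma. In particular, $p$ is unobstructed if $p^2\nmid\Delta(f)$.

\begin{proposition}\label{good}
Let $p>p_0$, $f\in\Z_p[x]$ and $p^2\nmid\Delta(f)$. The classes of the integral pairs with invariant $f$ are exactly the elements of $K_p$. If $(a,B)$ and $(a,\gamma\cdot B)$ are two such pairs, then $\gamma\in G(\Z_p)$.
\end{proposition}
\begin{proof}
For monic $f$ this is \cite[Proposition 2.11]{SW}. If $a$ is a unit, apply it to $f/a$. This gives the second assertion, and shows that there are $\#J[2](\Q_p)$ integral classes. The same two conclusions follow when $p\mid a$. Indeed, choose $r\in\Z_p$ with $f(r)$ a unit. The equivariant map $(a,T)\mapsto(f(r),(r-T)^{-1})$ preserves the discriminant, and it preserves integrality by Jacobi's formula for the minors of an inverse. Finally, the integral classes include $K_p$ by Proposition \ref{integral}, and $\#K_p=\#J[2](\Q_p)$.
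\end{proof}

Let $\Sigma$ be the closed cone of binary forms that are zero, or have at most $n-2$ distinct roots in $\P^1$, or satisfy $f_0=\Delta=0$. It has codimension two. An integral pair is \emph{degenerate at $p$} if $f\bmod p\in\Sigma$, or if $p\nmid a$ and $T\bmod p$ has an eigenspace of dimension at least two.

\begin{proposition}\label{weak}
Let $p>p_0$ and $f\in\Z_p[x]$. Suppose that $f\bmod p\notin\Sigma$ and $e=v_p(\Delta(f))\ge2$.
\begin{itemize}
\item[{\rm(a)}] If $(a,B)$ is integral with invariant $f$, the $\gamma\in G(\Q_p)$ for which $(a,\gamma\cdot B)$ is integral form at most $e+1$ cosets of $G(\Z_p)$. If $e\ge3$, one of these pairs is degenerate.
\item[{\rm(b)}] If $e=2$, there is a subgroup $H^+\subset H^1(\Q_p,J[2])$ containing a self-annihilating subgroup with index two, with annihilator $H^-$, such that every split class in $H^+\setminus H^-$ is represented by an irreducible degenerate integral pair.
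\end{itemize}
\end{proposition}
\begin{proof}
Here $a$ is a unit and $f=a((x-r)^2-D)h(x)$, where $v_p(D)=e$, the polynomial $h$ is separable modulo $p$, and $h(r)$ is a unit. Write $L=L_1\times L_2$ accordingly.

(a) The cosets inject into the homothety classes of $T$-stable lattices that are self-dual for a scalar multiple of $Q$. Such a lattice splits as $\Lambda_1\perp\Lambda_2$, and $\Lambda_2$ is a fractional ideal of the unramified algebra $L_2$. Hence the scalar has even valuation. We scale it to be a unit, and then $\Lambda_2$ is unique.

If the plane $\Lambda_1\otimes\Q_p$ is anisotropic, $\Lambda_1$ is unique too. The operator $T-r$ is then nilpotent and self-adjoint on the anisotropic space $\Lambda_1/p$, so it vanishes there. Otherwise $\Lambda_1$ has a hyperbolic basis $u,u'$, in which $B-rQ=\diag(b,b')$ with $v_p(bb')=e$. The self-dual lattices have bases $p^ju,p^{-j}u'$, and they are $T$-stable exactly when $0\le v_p(p^{2j}b)\le e$. If $e\ge3$, choose $j$ to make this valuation $1$ or $2$.

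(b) Now $L$ is unramified, so the unramified subgroup $H_{\rm ur}$ is its own annihilator and contains $W$. Its classes come from units of $L$, since $\widehat\Z$ has cohomological dimension one. Let $\xi_0$ be a class coming from $\alpha_0=(p,1)\in L_1\times L_2$. It is ramified. Put $H^+=H_{\rm ur}+\langle\xi_0\rangle$.

A class in $\xi_0+H_{\rm ur}$ is not distinguished, and comes from $\alpha_0u$ with $u$ a unit. Since $f'(\beta)/\alpha_0$ is a unit, the maximal order of $L$ is self-dual for $\langle\,,\rangle_{\alpha_0u}$. On its first factor $\beta\equiv r\pmod p$. This gives a degenerate integral pair.

It remains to see that no $\xi\in H_{\rm ur}\setminus H^-$ is split. Let $\xi$ come from the unit $u=(u_1,u_2)$. The cup product $\xi\cup\xi_0$ is the Hilbert symbol $({\rm Nm}\,u_1,p)$, so ${\rm Nm}\,u_1$ is not a square. On $L_1$, the form $\langle\,,\rangle_u$ is $p^{-1}$ times a unimodular form of discriminant ${\rm Nm}(u_1/h(\beta))$. This is a nonsquare, so that form is anisotropic. On $L_2$ the form is unimodular. By Springer's theorem their sum is not split.
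\end{proof}

\section{Interpretation using Lagrangian subspaces}

The graph $\cL_B=\{(u,Bu)\}$ of a symmetric matrix is a Lagrangian subspace of the standard symplectic space of dimension $2n$. Its Pl\"ucker coordinates are the minors of $B$. An integral pair is thus an integral point on the cone over the Lagrangian Grassmannian ${\rm LG}$, and its invariant is a linear function of that point.

\subsection{Denominators}

For $B\in V(\Q)$, let $\den(B)$ be the least common denominator of its minors. By the Smith normal form, this is the index in $\Z^n$ of $\Lambda_B=\{u\in\Z^n:Bu\in\Z^n\}$. Let $\nu(a)$ be the number of $B\in V(\Q)/V(\Z)$ with $\den(B)\mid a$. It is multiplicative, and counting matrices of rank at most one over $\F_p$ gives $\nu(p)=p^n$.

Let $b_r(e)$ count the sublattices $\Lambda\subset\Z^r$ of index $e$ together with a symmetric $\Q/\Z$-valued bilinear form on $\Z^r/\Lambda$. Then $\nu(a)\le b_n(|a|)$.

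\begin{lemma}\label{denoms}
We have $b_r(e)\le e^r\prod_{p\mid e}(1-1/p)^{-2r}$.
\end{lemma}
\begin{proof}
We may take $e$ to be a power of $p$. At most $(1-1/p)^{-r}p^{\sum(r+1-2i)e_i}$ sublattices have elementary divisors $p^{e_1}\ge\cdots\ge p^{e_r}$, and each carries $p^{\sum ie_i}$ forms. The product is $(1-1/p)^{-r}e^rp^{-\sum(i-1)e_i}$. Now sum over $e_2,\ldots,e_r$.
\end{proof}

Let $\cP(A,Y)$ be the set of integral pairs with $|a|\le A$ and $\|B\|\le Y$, where $\|\cdot\|$ is the largest absolute value of an entry. It contains $O(\nu(a)Y^d)$ pairs for each $a$. Every power of $\prod_{p\mid a}(1-1/p)^{-1}$ has bounded mean. So $\#\cP(A,Y)\ll N$, and by Cauchy--Schwarz, for any set $\mathcal A$ of nonzero integers in $[-A,A]$,
\begin{equation}\label{fewa}
Y^d\sum_{a\in\mathcal A}\nu(a)\ll N(\#\mathcal A/A)^{1/2}.
\end{equation}
In particular, for fixed $\eta>0$, the $a$ whose powerful part exceeds $X^\eta$ contribute $O(NX^{-\delta})$.

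\subsection{Heights on inner forms}

Fix $c\in H^1(\Q,G)$. Then $V_c$ is the space of symmetric elements for an orthogonal involution on $M_n(\Q)$, or on $M_m(D)$ for a quaternion division algebra $D=(b,b')$. In the second case, embed $D$ in $M_2(\overline\Q)$ using the generators
$\sqrt b\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$ and $\sqrt{b'}\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$.
The image is stable under transposition. The indices $1,\ldots,n$ now fall into \emph{blocks}, of size one in the first case and two in the second.

We identify $V_c(\Q)$ with the symmetric $n\times n$ matrices $B$ in this algebra, with $T=Q_c^{-1}B$ for a fixed invertible $Q_c\in V_c(\Q)$. By the Witt decomposition, we may choose $Q_c$ so that a maximal split torus of $G_c$ consists of diagonal matrices that are scalar on blocks.

Galois conjugation acts on $V_c(\Q)$ as conjugation by signed permutation matrices. Hence
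$$\Psi_v(B)=\max\{|M|_v:\ M\text{ a minor of }B\}\ge1$$
does not depend on the extension of $v$ to $\overline\Q$. Put $\den(B)=\prod_p\Psi_p(B)$, and call $(a,B)$ integral if $|a|_p\Psi_p(B)\le1$ for every $p$. These notions are invariant under the lattice $V_c(\Z)$ of matrices with integral entries. At almost all $p$ the torsor $c$ is trivial over $\Z_p$, and they agree there with the earlier ones.

The graphs $\cL_B$ form the open cell of a flag variety over $\Q$. It is a form of ${\rm LG}$, its Picard rank is one, and $\prod_v\Psi_v^{n+1}$ is an anticanonical height on it. By Franke, Manin and Tschinkel \cite{FMT}, such a variety has $O(H)$ rational points of anticanonical height at most $H$. Therefore
\begin{equation}\label{FMT}
\#\{B\in V_c(\Q)/V_c(\Z):\den(B)\le H\}\ll H^{n+1}\qquad(H>0).
\end{equation}
Also $\int_{V_c(\R)}\Psi_\infty^{-n-1}$ is finite, being the volume of the compact manifold of real points.

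\begin{lemma}\label{chart}
Let $\mu=\diag(e^{\lambda_i})$ be scalar on blocks, and write $x^+=\max(x,0)$. The number of $Z\in V_c(\Q)$ with $\det\mu\cdot\den(Z)\Psi_\infty(\mu^{-1}Z\mu^{-1})\le H$ is
$$O\Bigl(H^{n+1}\exp\sum_{i\le j}(-\lambda_i-\lambda_j)^+\Bigr).$$
If $c$ is trivial and we also require $\|\mu^{-1}Z\mu^{-1}\|>R\ge1$, the bound gains a factor $1/R$.
\end{lemma}
\begin{proof}
Tile $V_c(\R)$ by unit cubes $\mathcal C$. On each, $\Psi_\infty$ is constant up to a bounded factor. The set $\mu\mathcal C\mu$ is covered by $O(\exp\sum_{i\le j}(\lambda_i+\lambda_j)^+)$ fundamental domains for $V_c(\Z)$. Apply \eqref{FMT} to each, sum over $\mathcal C$, and use $(\det\mu)^{n+1}=\exp\sum_{i\le j}(\lambda_i+\lambda_j)$.

For the last assertion, pass to the eigenvalues $x_i$ of a real symmetric matrix. The measure $\Psi_\infty^{-n-1}dZ$ becomes at most a constant times $\prod(1+x_i^2)^{-(n+1)/2}\prod_{i<j}|x_i-x_j|\,dx\le\prod(1+x_i^2)^{-1}dx$.
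\end{proof}

\section{Orbit counting}

We first bound the cusp, which reduces every later estimate to a count in a box $\cP(A,Y)$. In a box we treat small moduli by Poisson summation, and large primes by a sieve along the lines of ${\rm LG}$ together with duality. We then count rational orbits with prescribed local behaviour.

\subsection{Cutting off the cusp}

Fix $c$. Write the elements of the identity component of the real split torus as $e^\z=\diag(e^{z_i})$, and put
$$\Theta(\z)=\sum_{i<j}(-z_i-z_j)^+.$$
The weights of the Lie algebra of $G_c$ are the $z_i+z_j$ with $i<j$. By reduction theory, $G_c(\Q)\backslash G_c(\A)$ is covered by a Siegel set whose elements have the form $e^\z k$, with $k$ in a fixed compact set, and whose Haar measure projects to $O(e^{-\Theta(\z)})d\z$. The same holds for $G(\Z)\backslash G(\R)$.

\begin{theorem}\label{cusp}
The number of irreducible integral pairs $(a,B)$, with $B\in V_c(\Q)$, such that
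$|a|\Psi_\infty(e^{-\z}Be^{-\z}/Y)\le A$ is
$O\bigl(Ne^{\Theta(\z)-\|\z\|/(3m)}\bigr)$.
\end{theorem}
\begin{proof}
Reorder the blocks so that $z_1\le\cdots\le z_n$. The form $Q_c$ pairs weight $z$ with weight $-z$, so $z_{n+1-i}=-z_i$. Put $y=\frac12\log Y\geq0$. Give the symplectic basis vectors $e_i$ and $e_i^*$ the lengths $e^{z_i+y}$ and $e^{-z_i-y}$. The resulting height of $\cL_B$ is
$$Y^{n/2}\den(B)\Psi_\infty(e^{-\z}Be^{-\z}/Y).$$

Order these $2n$ vectors by increasing length, keeping blocks together, in such a way that $e_i\leftrightarrow e_i^*$ reverses the order. Call a basis vector a \emph{pivot} if it is the last one occurring in some vector of $\cL_B$. There are $n$ pivots. They form a union of blocks, since ranks of matrices over $D$ are even. They include exactly one of $e_i$ and $e_i^*$, since $\cL_B$ is isotropic. So $\cL_B$ is the graph of a matrix $Z\in V_c(\Q)$ over the span of its pivots. Let $\lambda_1\le\cdots\le\lambda_n$ be the logarithms of their lengths.

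By the product formula, the height of $\cL_B$ is the quantity in Lemma \ref{chart}. The possible $a$ are the multiples $ja_0$ of an integer $a_0\ge\den(B)$. Apply the lemma with $H=AY^{n/2}/|j|$ and sum over $j$. Each of the at most $2^n$ sets of pivots contributes $O(Ne^{\Theta(\z)-\sigma})$, where
$$\sigma=\Theta(\z)-\sum_{i\le j}(-\lambda_i-\lambda_j)^+.$$
It remains to show that $\sigma\ge z_n/(3m)$ for the pivots of an irreducible pair.

Put $P(r)={\rm Span}\{e_i:z_i\le r\}$. By definition,
$$\#\{j:\lambda_j\le r\}=\dim\{u\in P(r-y):Tu\in P(r+y)\}.$$
No proper nonzero $P(r)$ is $T$-stable. Indeed, either it or its orthogonal complement is isotropic, and $T$ has no isotropic eigenvector. Taking $r=\lambda_j$, we deduce that
$$u_j:=\lambda_j-z_j-y\ge0\quad(j\le n),\qquad u'_j:=\lambda_j-z_{j+1}+y\ge0\quad(j<n).$$
Put $d_j=z_{j+1}-z_j$, so that $u_j-u_j'=d_j-2y$. We claim that $u'_{m-1}\ge d_m$. Otherwise $z_m\le\lambda_{m-1}+y<z_{m+1}$. Then $P=P(\lambda_{m-1}+y)$ is a maximal isotropic subspace, and $T$ maps a hyperplane of $P$ into $P$. Thus $B|_P$ has rank one. This is impossible in the quaternionic case. In the other case $Q_c$ is split, and the pair is distinguished by (O3). The claim follows.

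We have $\lambda_i+\lambda_n\ge0$, and $\lambda_i+\lambda_j=z_i+z_{j+1}+u_i+u_j'$ for $j<n$. Hence
$$\sigma=\sum_{i\le j<n}\min\bigl(u_i+u'_j,\ (-z_i-z_{j+1})^+\bigr),$$
and every term is nonnegative. We may suppose that $\sigma<z_n/2$. The term $(1,m-1)$ gives $d_m\le u'_{m-1}\le\sigma$, because $-z_1-z_m\ge z_n$. The term $(1,m)$ gives $u'_m\le\sigma$, because $-z_1-z_{m+1}=z_n-d_m/2>\sigma$. So $2y\le d_m+u'_m\le2\sigma$. For $i<m$, we now have $u_i\ge d_i-2\sigma$ and $-z_i-z_{i+1}\ge d_i$, and the term $(i,i)$ gives $d_i\le3\sigma$. Therefore $z_n=d_1+\cdots+d_{m-1}+d_m/2\le3m\sigma$.
\end{proof}

\begin{proposition}\label{box}
Let $R\ge1$. All but $O(NR^{-\delta})$ of the $G(\Z)$-orbits of irreducible integral pairs with invariant in $\cF(A,Y)$ meet $\cP(A,RY)$.
\end{proposition}
\begin{proof}
Decompose $\R^n$ into orthogonal $T$-stable lines and planes. This shows that each real orbit has a representative whose operator is normal for a fixed Euclidean norm. If $\theta_i$ are the roots of $f$, this representative satisfies
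$$|a|\Psi_\infty(B/Y)\ll|a|\prod\max(1,|\theta_i|/Y)\ll A,$$
since the middle term is the Mahler measure of $Y^{-n}f(Yx)$. Stabilizers have bounded order. So, for a large constant $C$, every orbit contributes $\gg1$ to
$$\int_{G(\Z)\backslash G(\R)}\#\{(a,B):|a|\Psi_\infty(h^{-1}\cdot B/Y)\le CA\}\,dh.$$
Restrict the count to irreducible integral pairs with $\|B\|>RY$, and fix a small $\theta>0$. The range $e^{\|\z\|}>R^\theta$ contributes $O(NR^{-\delta})$ by Theorem \ref{cusp}. In the remaining range $|a|\Psi_\infty(B/Y)\ll R^{2n\theta}A$. There the last part of Lemma \ref{chart} bounds the count by $O(NR^{2n(n+1)\theta-1})$.
\end{proof}

\subsection{Estimation in the main body}

We use Tamagawa measures on $G_c$ and $V_c$. The usual change of variables (see \cite[\S4.5]{SW}), applied to $f/a$, gives
\begin{equation}\label{mass}
\int_{V_c(\Q_v)}\Phi(B)\,dB=|\mathcal Ja^{-n}|_v\int_{f_0=a}\frac1{\#J_f[2](\Q_v)}\sum_{[B]}\int_{G_c(\Q_v)}\Phi(h^{-1}\cdot B)\,dh\;df_1\cdots df_n.
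\end{equation}
Here $\mathcal J\in\Q^\times$ is a constant and $[B]$ runs over the orbits with invariant $f$. The formula comes from an identity between invariant differential forms, so it is unaffected by twisting.

For $p>p_0$, Proposition \ref{good} and \eqref{mass} show that the $B\in V(\Q_p)$ with $(a,B)$ integral and $p^2\nmid\Delta$ have measure
$|a|_p^{-n}\Vol(G(\Z_p))\Vol\{f:f_0=a,\ p^2\nmid\Delta\}$.
The first volume is $1+O(p^{-2})$. The second is $1+O(p^{-2})$ if $p\nmid a$, and $1+O(p^{-1})$ if $p\,\|\,a$. Since $\nu(1)=1$ and $\nu(p)=p^n$, subtraction gives
\begin{equation}\label{badvol}
\Vol\{B:(a,B)\text{ integral},\ p^2\mid\Delta\}\ll\nu(p^{v_p(a)})\gcd(a,p^2)/p^2.
\end{equation}
This bound is trivial if $p^2\mid a$.

\begin{lemma}\label{poisson}
Fix $c$. Let $a$ be a nonzero integer, and let $q$ be divisible by its powerful part and by the finitely many exceptional primes for $c$. Let $\Phi(B)=\Phi_\infty(B/Y)\prod_p\Phi_p(B)$, where $\Phi_\infty$ lies in a fixed bounded family of smooth compactly supported functions. For $p\nmid q$, let $\Phi_p$ be the indicator function of the integrality of $(a,B)$. For $p\mid q$, let $\Phi_p$ be bounded by $1$, supported in $q^{-1}V_c(\Z_p)$ and invariant under $qV_c(\Z_p)$. Then
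$$\sum_{B\in V_c(\Q)}\Phi(B)=\int_{V_c(\A)}\Phi+O\bigl(q^{O(1)}|a|^{n-1/2}Y^{d-1}\bigr).$$
\end{lemma}
\begin{proof}
Apply Poisson summation. The frequencies are $\chi/q$, with $\chi$ in the dual lattice of $V_c(\Z)$. Let $\chi\ne0$. The real place contributes $O(Y^d(Y\|\chi\|/q)^{-d-2})$, and the primes dividing $q$ contribute $O(q^d)$. A prime $p\mid a$ with $p\nmid q$ contributes a character sum over the matrices of rank at most one, which equals
$$1-\#\P^{n-1}(\F_p)+p\cdot\#\{[u]\in\P^{n-1}(\F_p):\chi(uu^t)=0\}.$$
This is $O(p^{n-1})$ unless $p\mid\chi$, when it is $p^n$. These primes together contribute $O(|a|^{n-1/2}\|\chi\|)$. Now sum over $\chi$.
\end{proof}

Summed over $|a|\le A$, the error is $O(q^{O(1)}NX^{-1/2})$. When using the lemma, we first discard by \eqref{fewa} the $a$ whose powerful part exceeds a small power of $X$.

Call $f$ \emph{generic} if its Galois group is $S_n$, and call a pair generic if it is irreducible with generic invariant. Call $f$, or a pair with invariant $f$, \emph{$\epsilon$-singular at $v$} if the polynomial $f_0\Delta$ has $v$-adic absolute value less than $\epsilon$ at $f^{(v)}$.

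\begin{proposition}\label{small}
There is an $\eta\in(0,1)$ such that the following hold for the pairs in $\cP(A,Y)$, and also for the forms in $\cF(A,Y)$.
\begin{itemize}
\item[{\rm(a)}] The number for which $r^2\mid\Delta$, for some squarefree $r\in(M,X^{2\eta}]$ with no prime factor $\le p_0$, is $O(N(M^{-1/2}+X^{-\delta}))$.
\item[{\rm(b)}] The number that are not generic is $o(N)$.
\item[{\rm(c)}] For fixed $v$ and $\epsilon$, at most $(\epsilon'+o(1))N$ are $\epsilon$-singular at $v$, where $\epsilon'\to0$ as $\epsilon\to0$.
\end{itemize}
\end{proposition}
\begin{proof}
We treat pairs. For forms, the same arguments apply with direct counting in place of Lemma \ref{poisson}, since $f_1,\ldots,f_n$ range over intervals of length at least $X$.

(a) Assume that the powerful part of $a$ is at most $X^\eta$. By \eqref{badvol} and Lemmas \ref{denoms} and \ref{poisson}, a given $r$ contributes
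$$\ll r^{-7/4}Y^d\sum_{0<|a|\le A}\nu(a)\gcd(a,r^2)+NX^{O(\eta)-1/2}\ll Nr^{-3/2}$$
if $\eta$ is small. Sum over $r>M$.

(b) If a pair is not generic, then either it is distinguished, or some separable factorization type of degree $n$ occurs for $f$ modulo no prime. By Proposition \ref{good} and \eqref{mass}, each of these finitely many alternatives excludes a compact open subset of $V(\Z_p)$ of measure $\gg1$, for every $p>p_0$ not dividing $a$. For the first alternative, use the $f$ that split into distinct linear factors modulo $p$; these have $2^{2g}>2$ integral classes. Choose $j$ primes so large that the $a$ divisible by one of them contribute at most $N/j$ in \eqref{fewa}. Apply Lemma \ref{poisson} at these primes, and let $j\to\infty$.

(c) By \eqref{fewa}, we may assume that $|a|_v$, or $|a|/A$ if $v=\infty$, is bounded below. Then $B$, or $B/Y$, lies in a fixed compact set and in a small neighbourhood of the discriminant hypersurface. Apply Lemma \ref{poisson}.
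\end{proof}

\subsection{A geometric sieve}

The following is a version of Ekedahl's sieve (\cite{E}, \cite{B}). The pairs do not form a lattice, so we cover them by lines in ${\rm LG}$.

\begin{proposition}\label{geo}
Fix $\eta\in(0,1)$. The number of pairs in $\cP(A,Y)$ with $\Delta\ne0$ that are degenerate at some prime $p>X^\eta$ is $O(NX^{-\delta})$. The same bound holds for the $f\in\cF(A,Y)$ with $f\bmod p\in\Sigma$ for some $p>X^\eta$.
\end{proposition}
\begin{proof}
We begin with forms. Some nonzero homogeneous integer polynomial in $f_0,\ldots,f_{n-1}$ vanishes on $\Sigma$. It is zero for a proportion $O(1/X)$ of the forms, and otherwise it leaves $O(1)$ choices for $p$. The condition $p\mid\Delta$ then leaves $O(1)$ classes for $f_n$ modulo $p$, unless $p$ divides both $f_0$ and $f_1$. That happens for a proportion $O(X^{-\eta})$. This proves the bound for forms.

Now consider pairs. Fix $\theta>0$, small in terms of $\eta$ and $n$, and put $U=A^{1/n}X^{-\theta}$.

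\emph{Step 1: two reductions.} By \eqref{FMT}, the pairs with $|a|/\den(B)>X^\theta$ number $O(NX^{-\theta})$. We claim the same bound for those for which $\Lambda_B$ has a nonzero vector of length at most $U$. Write this vector as $ju$, with $u$ primitive. The group ${\rm SL}_n(\Z)$ permutes the classes $B\bmod V(\Z)$ of denominator $e$, and it is transitive on primitive vectors modulo $e$. So the proportion of these classes with $ju\in\Lambda_B$ is $O(\gcd(j,e)^n/e)$. Summing over $j$ and $u$ gives $O(U^ne^{\epsilon-1})$. The number of pairs is therefore $\ll Y^d\sum_{e\le A}(A/e)\nu(e)U^ne^{\epsilon-1}\ll NX^{-\theta}$.

Let $Z_0\subset{\rm LG}$ be the closed set, over $\Z$, of Lagrangians whose invariant lies in $\Sigma$ or which meet one of the spaces $\{(yu,xQu)\}$, for $[x:y]\in\P^1$, in dimension at least two. For each remaining pair, $\cL_B\bmod p$ lies in $Z_0$, and the dual lattice $\Lambda_B^*=\Z^n+B\Z^n$ has a basis of vectors of length $O(1/U)$. It suffices to count these $B$, at the cost of a factor $O(X^\theta)$.

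\emph{Step 2: choosing a line.} A primitive $w\in\Lambda_B^*$ defines the line $\ell$ of all Lagrangians containing
$$\cK=\{(u,Bu):u\in\Lambda'\},\qquad\Lambda'=\Lambda_B\cap w^\perp.$$
It is the closure of $\{B+\lambda ww^t\}$. In suitable eigencoordinates $w_i$ over $\overline\Q$, the invariants along $\ell$ form the pencil spanned by $f$ and $f\sum w_i^2/(x-\theta_i)$. The second polynomial is an arbitrary one of degree less than $n$. So for general $w$ the pencil avoids $\Sigma$ and has no base point. Then $\ell$ avoids $Z_0$ over $\overline\Q$, since an intersection of dimension two as above would meet $\cK\otimes\overline\Q$ and give a base point.

Define $Z_{j+1}$ to be the set of points all of whose lines lie in $Z_j$. These sets are closed over $\Z$, since the incidence projections are smooth. Any two Lagrangians are joined by a chain of $n$ lines, so $Z_n$ is empty modulo large $p$. Take $j$ with $\cL_B\bmod p\in Z_j\setminus Z_{j+1}$. We choose $w$ so that
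$$\ell\cap Z_0=\emptyset\ \text{ over }\overline\Q,\qquad\ell\bmod p\not\subset Z_j.$$
This requires $w$ to avoid one hypersurface of bounded degree in characteristic zero and one modulo $p$. So its coordinates in the above basis may be taken bounded. The covolume $D=\den(B)|w|$ of $\Lambda'$ is then $O(A/U)$. It depends only on $\ell$.

\emph{Step 3: counting lines.} Let $v\in\Z^n$ be primitive and proportional to $w$. Then $\Lambda'$ has index $e=D/|v|$ in $\Lambda_v=\Z^n\cap v^\perp$. The line is determined by $v$ and the image of $B$ in $V(\R)/\R vv^t$. This image has size $O(Y)$ and lies in the lattice defined by $B\Lambda'\subset\Z^n$. That lattice contains the image of $V(\Z)$, which has bounded generators and covolume $\asymp|v|^{-2}$. The index is $e$ times the number of symmetric forms on $\Lambda_v/\Lambda'$. By Lemma \ref{denoms}, the number of lines with $D\le D_0$ is
\begin{equation}\label{lines}
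\ll Y^{d-1}\sum_{|v|\le D_0}|v|^2\sum_{e\le D_0/|v|}e\,b_{n-1}(e)\ll Y^{d-1}D_0^{n+2}.
\end{equation}

\emph{Step 4: counting on a line.} The rational points of $\ell$ are the primitive vectors, up to sign, of $\cK^\perp/\cK\simeq\Z^2$. This lattice has a basis $(u_0,Bu_0)$, $(u_1,Bu_1+w)$ with $w\cdot u_0=1$. The vector with coordinates $(s_0,s_1)$ gives the matrix
$$B+\frac{s_1}{s_0+s_1w\cdot u_1}\,ww^t,\quad\text{of denominator }\den(B)\,|s_0+s_1w\cdot u_1|.$$
So the matrices that we are counting lie in a parallelogram centred at the origin, of area $O(A^2Y/D^2)$.

The equations of $Z_0$ restrict on $\ell$ to binary forms with coefficients of size $X^{O(1)}$ and no common zero. By taking resultants, $\ell\bmod p$ meets $Z_0$ for only $O(1)$ primes $p>X^\eta$. If $\ell\bmod p\not\subset Z_j$, it meets $Z_j$ in $O(1)$ points. Each point defines a sublattice of index $p$, which has $O(1+A^2Y/(D^2p))$ primitive vectors in the parallelogram. Summing dyadically with \eqref{lines}, we find that the number of $B$ is
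$$\ll Y^{d-1}(A/U)^{n+2}+Y^dA^2(A/U)^nX^{-\eta}\ll NX^{(n+2)\theta}\bigl(X^{-2/n}+X^{-\eta}\bigr).$$
This suffices when $\theta$ is small.
\end{proof}

\subsection{A squarefree sieve}

From now on $\eta$ is as in Proposition \ref{small}. Let $\Sel^\pm(f)$ be the Selmer groups defined by the $K_v^\pm$. Let $s(f)$ be the number of obstructed places, and let $r(f)$ be the product of the obstructed primes exceeding $p_0$. Clearly $\#\Sel_2(J_f)\le2^{s(f)}\#\Sel^-(f)$. By Propositions \ref{inv} and \ref{integral}, the non-distinguished elements of $\Sel^-(f)$ give distinct orbits of irreducible integral pairs with invariant $4^nf$. So Proposition \ref{box} gives, for $\mathcal E\subset\cF(A,Y)$ and $R\ge1$,
\begin{equation}\label{transfer}
\sum_{f\in\mathcal E}\#\Sel^-(f)\le2\#\mathcal E+\#\{\text{pairs in }\cP(4^nA,RY)\text{ with invariant in }4^n\mathcal E\}+O(NR^{-\delta}).
\end{equation}

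\begin{proposition}\label{obstructed}
For $M\ge1$, the sum of $\#\Sel_2(J_f)$ over the $f\in\cF(A,Y)$ with $r(f)\ge M$ is $O(NM^{-\delta})$.
\end{proposition}
\begin{proof}
If $p\mid r(f)$, then $f\bmod p$ has no simple root, so it lies in $\Sigma$ and $p^2\mid\Delta$. If $r(f)>M$ and $M\le X^\eta$, then $r(f)$ has a prime factor exceeding $X^\eta$ or a divisor in $(M,X^{2\eta}]$. Also $r(f)\ll X^{O(1)}$. Propositions \ref{small}(a) and \ref{geo} therefore show, for every $M\ge1$, that $O(NM^{-\delta})$ forms in $\cF(A,Y)$ and pairs in $\cP(A,Y)$ have $\Delta\ne0$ and $r(f)\ge M$. Apply \eqref{transfer} with $R$ a small power of $M$. This gives the bound with $\Sel^-$ in place of $\Sel_2$. Since $2^{s(f)}\ll r(f)^\epsilon$, a dyadic decomposition finishes the proof.
\end{proof}

The case $M=1$ already shows that the average size of $\Sel_2(J_f)$ is bounded. For its exact value we need the following uniformity estimate. For forms with $A=1$ or $Y=1$, stronger bounds are known \cite{BSW}.

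\begin{theorem}\label{tail}
Fix $M>p_0$. The number of pairs in $\cP(A,Y)$, and the number of forms in $\cF(A,Y)$, with $p^2\mid\Delta$ for some prime $p>M$ is $O(NM^{-1/2})+o(N)$. The first implied constant is independent of $M$.
\end{theorem}
\begin{proof}
Let $S$ consist of $\infty$ and the primes up to $M$, and fix $\epsilon>0$. By Propositions \ref{small} and \ref{geo}, it suffices to prove the bound $o(N)$ for those forms and pairs for which
\begin{itemize}
\item $f$ is not $\epsilon$-singular at any $v\in S$;
\item the set $E$ of primes $p>M$ with $p^2\mid\Delta(f)$ is nonempty, and each $p\in E$ satisfies $p>X^\eta$ and $f\bmod p\notin\Sigma$.
\end{itemize}
Constants may now depend on $M$ and $\epsilon$. Note that $\sum_{p\in E}v_p(\Delta)=O(1)$.

Fix such an $f$. Let $\cG$ be the Selmer group with no condition at $2$ and the condition $K_v^\circ$ elsewhere. Its elements are split by \eqref{recip}, and $\#\cG\ge\#K_2\ge2^g\ge4$ by \eqref{GW}.

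We first show that $O(\#\cG)$ pairs in $\cP(A,Y)$ have invariant $f$. By Proposition \ref{good}, their classes lie in $K_v$ for $v\notin S\cup E$. The local cohomology groups have bounded order, so there are $O(\#\cG)$ such classes. Suppose that $(a,B)$ and $(a,\gamma\cdot B)$ both lie in $\cP(A,Y)$. For $v\in S$ the two matrices, divided by $Y$ if $v=\infty$, lie in a fixed compact subset of the locus of nonzero discriminant. The action on this locus is proper, so $\gamma$ lies in a fixed compact subset of $G(\Q_v)$. By Propositions \ref{good} and \ref{weak}(a), $\gamma$ lies in one of $O(1)$ cosets of $\prod_{p\notin S}G(\Z_p)$. Since $G(\Q)$ is discrete in $G(\A)$, there are $O(1)$ choices for $\gamma$.

The form $f$ lies in a fixed compact subset of $\{f_0\Delta\ne0\}$ over $\Q_2$. So there is a fixed power $b$ of $2$ such that every split class over $\Q_2$ has a representative with $(ba,B)$ integral. Let $\mathcal D(f)$ be the number of $G(\Z)$-orbits of irreducible integral pairs with invariant $bf$ that are degenerate at some prime of $E$. We claim that
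$$\mathcal D(f)\gg\#\cG.$$
Choose $p\in E$. If $v_p(\Delta)\ge3$, Propositions \ref{integral} and \ref{weak}(a) give $\mathcal D(f)\ge\#\cG-2\ge\#\cG/2$. If $v_p(\Delta)=2$, let $\cG^\pm$ be the Selmer groups with the conditions $H^\pm$ at $p$ and $K_v^\circ$ at all other places. They are dual to each other, and $\#\cG^+=2\#\cG^-$ by \eqref{GW}. Each element of $\cG^+\setminus\cG^-$ is split away from $p$, hence split by \eqref{recip}. Propositions \ref{integral} and \ref{weak}(b) now give $\mathcal D(f)\ge\#\cG^-\gg\#\cG$. This proves the claim.

So both the forms and the pairs in question number $O(\sum_f\mathcal D(f))$. By Propositions \ref{box} and \ref{geo}, this sum is $O(NR^{-\delta})+o(N)$ for every fixed $R$, and hence is $o(N)$.
\end{proof}

\subsection{Rational orbits with local conditions}

Let $S$ be a finite set of places containing $\infty$ and all $p\le p_0$. For $v\in S$, let $\psi_v\ge0$ be compactly supported in $\{f_0\Delta\ne0\}$. We require $\psi_\infty$ to be smooth, and $\psi_p$ to be locally constant and supported on integral forms. Assume that $v$ is obstructed either everywhere or nowhere on the support of $\psi_v$, and let $s$ be the number of places of the first kind. Put $\psi(f)=\prod_{v\in S}\psi_v(f^{(v)})$ if $p^2\nmid\Delta(f)$ for all $p\notin S$, and $\psi(f)=0$ otherwise.

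A \emph{type} $\mathcal T$ is a choice of one of the four cosets of Proposition \ref{inv} at each of the $s$ obstructed places. We take $K_v$ at every other place, and write $\mathcal T_v$ for the chosen set. The type is \emph{admissible} if the values of $t$ on the chosen cosets sum to zero. Let $\mathcal T(f)$ be the set of non-distinguished global classes that lie in every $\mathcal T_v$. By \eqref{recip}, it is empty unless $\mathcal T$ is admissible.

\begin{theorem}\label{count}
For an admissible type $\mathcal T$,
$$\sum_{f\ {\rm generic}}\psi(f)\,\#\mathcal T(f)\le4\cdot2^{-s}\sum_f\psi(f)+o(N).$$
Equality holds if $\mathcal T_v=K_v^-$ for all $v$.
\end{theorem}
\begin{proof}
The classes in question are split outside $S$. Their images $c\in H^1(\Q,G)$ therefore lie in a finite set, indexed by the tuples $(c_v)_{v\in S}$ that satisfy \eqref{recip}. Fix such a $c$. Trivialize it at each $p\notin S$, compatibly with the integral structure for almost all $p$.

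For $p\notin S$, let $\Phi_p(a,B)$ be the indicator function of the integral pairs with $p^2\nmid\Delta$, divided by $\Vol(G(\Z_p))$. For $v\in S$, choose a smooth or locally constant $\Phi_v\ge0$, compactly supported in $\Q_v^\times\times V_c(\Q_v)$, whose integral over $G_c(\Q_v)$ is $\psi_v(f)$ on the orbits with class in $\mathcal T_v$ and is zero on the others. To construct it, take a bump function that meets all the relevant orbits, divide it by its orbital integral, and multiply by the desired value. Put
$$\Phi(a,B)=\Phi_\infty(a/A,B/Y)\prod_p\Phi_p(a,B).$$
Generic pairs have trivial rational stabilizer. By (O1), Proposition \ref{good} and unfolding, the contribution of $c$ is
\begin{equation}\label{unfold}
\int_{G_c(\Q)\backslash G_c(\A)}\ \sum_{(a,B)\ {\rm generic}}\Phi(a,h^{-1}\cdot B)\,dh.
\end{equation}
On a Siegel set, a nonzero term has $(ba,B)$ integral for a fixed integer $b$, and $|a|\Psi_\infty(e^{-\z}Be^{-\z}/Y)\ll A$. By Theorem \ref{cusp}, the integrand divided by $N$ is bounded by an integrable function independent of $A$ and $Y$.

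Fix $h$, and put $I_c=\sum_{a\ne0}\int_{V_c(\A)}\Phi(a,B)\,dB\ll N$. Drop the genericity condition, and drop the conditions $p^2\nmid\Delta$ for $p>M$. Lemma \ref{poisson} and \eqref{badvol} evaluate the resulting sum as $I_c+O(N/M)+o(N)$. Letting $M\to\infty$, we see that the integrand is at most $I_c+o(N)$.

If $c$ is trivial, the added terms correspond to pairs $(ba,B)\in\cP(CA,CY)$, with $b$ and $C$ depending only on $h$ and $\Phi$. Proposition \ref{small}(b) and Theorem \ref{tail} then show that the integrand equals $I_c+o(N)$.

The Tamagawa number of $G_c$ is $4$ (\cite{O}, \cite{K2}). By Fatou's lemma, \eqref{unfold} is at most $4I_c+o(N)$. For trivial $c$, dominated convergence gives equality. Only the trivial $c$ contributes when all $\mathcal T_v=K_v^-$.

Finally, evaluate $I_c$ by \eqref{mass}. The factors $|\mathcal Ja^{-n}|_v$ cancel by the product formula. Since $\mathcal T$ is admissible, each element of $\prod_{v\in S}\mathcal T_v$ occurs for exactly one $c$. Moreover
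$$\prod_{v\in S}\frac{\#\mathcal T_v}{\#J_f[2](\Q_v)}=2^{-s}\prod_{v\in S}|2|_v^{-g}=2^{-s}.$$
Hence $\sum_cI_c$ is $2^{-s}$ times the sum over $a$ of the product of the local integrals of $\psi$ on $\{f_0=a\}$. By direct counting and Theorem \ref{tail} for forms, this sum is $\sum_f\psi(f)+o(N)$.
\end{proof}

\section{Proof of the main results}

\subsection{The uniform statement}

We first reduce Theorem \ref{uniform} to the weights $\psi$ of \S4.5. By Proposition \ref{obstructed}, the forms with $r(f)$ large contribute an arbitrarily small multiple of $N$. On the other forms, $\#\Sel_2(J_f)\ll\#\Sel^-(f)$. Now use \eqref{transfer}, with $R$ large and fixed, together with Proposition \ref{small} and Theorem \ref{tail}. With an error that is an arbitrarily small multiple of $N$, we may discard the non-generic forms, then those with $p^2\mid\Delta$ for some $p$ outside a large finite set $S$, and then those that are $\epsilon$-singular at some $v\in S$, for a small $\epsilon$. The total sum is $O(N)$, so we may also replace $\phi_\infty$ by a uniformly close smooth function. The obstructed locus at each place is open and closed in $\{\Delta\ne0\}$. It therefore suffices to treat $\phi=\psi$, summing over generic $f$.

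Say that a function of $f$ has \emph{mean} $\lambda$ if its $\psi$-weighted sum over generic $f$ is $\lambda\sum\psi(f)+o(N)$. For generic $f$ we have $W\ne0$, since $S_n$ preserves no partition of the roots into two sets of odd size.

If $s=0$, then $\Sel_2(J_f)=\Sel^-(f)$ contains both distinguished classes. By Theorem \ref{count}, its size has mean $2+4=6$.

Suppose that $s\ge1$. Then $W$ lies in $\Sel^+(f)$ but not in $\Sel_2(J_f)$. By Theorem \ref{count}, $\#\Sel^-(f)$ has mean $1+4\cdot2^{-s}$. By \eqref{GW}, $\#\Sel^+(f)=2^s\#\Sel^-(f)$. Hence
$$\sum_{\mathcal T}\#\mathcal T(f)=\#\Sel^+(f)-2\quad\text{has mean }2^s+2.$$
On the other hand, Proposition \ref{inv} and orthogonality of the characters of $(\Z/2)^2$ show that there are $(4^s+2\cdot2^s)/4$ admissible types. The upper bounds of Theorem \ref{count} thus add up to
$$4\cdot2^{-s}\cdot\frac{4^s+2\cdot2^s}4=2^s+2.$$
So every one of them is attained.

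The types that make up $\Sel_2(J_f)$ use $K_v^-$ or $K_v\setminus K_v^-$ at each obstructed place. Exactly $2^{s-1}$ of them are admissible. Adding the zero class, we find that $\#\Sel_2(J_f)$ has mean
$$1+2^{s-1}\cdot4\cdot2^{-s}=3.$$
This proves Theorem \ref{uniform}.

\subsection{The average size of the $2$-Selmer group}

Take $Y=1$ and let $A\to\infty$. Since $\#\Sel_2\ge0$ and $\kappa\le6$, approximation from above and below allows $\phi_\infty$ to be the indicator function of any bounded set whose boundary has measure zero. In particular, the forms with $f_0\ne0$ on a fixed hyperplane through the origin contribute $o(N)$. A separable form with $f_0=0$ is carried by $(x,y)\mapsto(x,jx+y)$, for some $1\le j\le n$, to a form with nonzero leading coefficient that vanishes at $(1,-j)$. So the forms with $f_0=0$ also contribute $o(N)$.

Being unobstructed at every prime is an acceptable condition. By Theorem \ref{tail}, the density $\rho_g$ exists and is the product of its local densities. These are positive and equal to $1+O(p^{-2})$, so $\rho_g>0$. For odd $g$, the real place is obstructed when $f$ is negative definite \cite{GH}, so $\rho_g<1$. Applying Theorem \ref{uniform} to all curves, and to the curves with no obstructed place, proves Theorem \ref{main}.

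Finally, take $A=1$ and let $Y\to\infty$. Replace each polynomial \eqref{monic} with $|c_i|\le Y^i$ by its translates under $x\mapsto x+j$, for the integers $0\le j<Y$. The resulting forms are those with $f_0=1$ and $n\mid f_1$ that satisfy the minimality conditions and have $f^{(\infty)}$ in a fixed bounded semialgebraic set. These congruence conditions are acceptable, and $\kappa(f)=6$ throughout. Approximating the indicator function of this set within the hyperplane $f_0=1$, we conclude from Theorem \ref{uniform} that the average in Theorem \ref{old} is exactly $6$.

\end{document}
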